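\documentclass{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Non-abelian quotients of the conifold and Toda curves]{All-genus mirror
symmetry for non-abelian quotients of the conifold and relativistic Toda curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14N35 (primary), 14J33, 14H70, 81T30}
\keywords{Mirror symmetry, orbifold Gromov-Witten theory, topological recursion,
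McKay correspondence, relativistic Toda chain.}

\begin{abstract}
The quotient of the resolved conifold by a binary dihedral, tetrahedral,
octahedral or icosahedral group is a Calabi-Yau orbifold which is not toric.
Borot and Brini proposed that its mirror is the spectral curve of the
relativistic Toda chain of type $D$ or $E$. We prove that the topological
recursion on this curve computes the Gromov-Witten potentials of the orbifold, in
every genus and every degree. Both sides are solved on a symmetric slice of the
moduli space, where Weyl-invariant combinations of one resolvent turn out to be
polynomials. A system of flatness equations then carries the identity off the
slice.
\end{abstract}
\maketitle

\section{Overview}

The topological string on a toric Calabi-Yau threefold is governed by a single
algebraic curve, its Hori-Vafa mirror \cite{HV}. The precise form of this
statement is the remodeling conjecture of \cite{BKMP}, which is now a theorem.

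\begin{prop}[Eynard-Orantin \cite{EO2}, Fang-Liu-Zong \cite{FLZ}]
After the mirror map, the Gromov-Witten potentials of a semi-projective toric
Calabi-Yau $3$-orbifold are computed in all genera by the topological recursion
\cite{EO1} on its Hori-Vafa curve.
\end{prop}

Cyclic quotients of the conifold belong to this class. Brini, Griguolo, Seminara
and Tanzini \cite{BGST} constructed their mirror curves and, taking mirror
symmetry as given, compared them with the spectral curves of Chern-Simons theory
on lens spaces. We are concerned with non-abelian quotients, for which mirror
symmetry is itself the question. Let $\Gamma\subset SU(2)$ be finite and
non-abelian, and set
$$\X=\big[\,\mathrm{Tot}\big(\mathcal{O}_{\PP^1}(-1)\otimes\C^2\big)/\Gamma\,\big].$$
This orbifold is not toric, and the Hori-Vafa construction does not apply to it.

Geometric engineering \cite{KKV, Ne} suggests a substitute. Let $G$ be the simply
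connected group of type $D_r$, $E_6$, $E_7$ or $E_8$ attached to $\Gamma$ by the
McKay correspondence. Let $T$ be a maximal torus, $W$ the Weyl group,
$\chi_1,\dots,\chi_r$ the fundamental characters and $\star$ the trivalent node
of the Dynkin diagram. Borot and Brini \cite{BB} proposed as the mirror of $\X$
the spectral curves of the affine relativistic Toda chain of $G$ \cite{FM}. Up to
a rescaling of the spectral parameter $\lambda$, these are the images under the
weights of $G$ of the $W$-covers of the $\lambda$-line
\begin{equation}\label{toda}
\chi_k(\mathsf g)=u_k-\delta_{k\star}\sqrt{Q}\,(\lambda+\lambda^{-1}),
\qquad \mathsf g\in T,\quad k=1,\dots,r.
\end{equation}

\medskip
\noindent{\bf Open problem} (\cite{BB, Br}){\bf .} {\it Show that the topological
recursion on the curves \eqref{toda} computes the Gromov-Witten potentials of
$\X$, with $Q$ counting the degree along $\PP^1$.}
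\medskip

The papers \cite{BB, Br} match a one-parameter subfamily of \eqref{toda} with the
LMO invariant of $S^3/\Gamma$, and leave this problem open. Progress since then
has been confined to degree zero along $\PP^1$.

\begin{prop}[\cite{BMS, FLM, FL}]
The degenerate Toda curves at $Q=0$ compute the genus zero theory of the ADE
resolutions. In type $D$ they compute in all genera the theory of
$[\C^2/\Gamma]\times\C$ and of its crepant resolution.
\end{prop}

To our knowledge no case with $\Gamma$ non-abelian and $Q\neq0$ has been proved,
even in genus zero. We solve the problem for every $\Gamma$.

Write $\lambda=e^x$ and $\mathsf g=e^{\ii y}$, with $y$ in the Cartan subalgebra
$\fh$. Let $\varrho_0=1,\varrho_1,\dots,\varrho_r$ be the irreducible characters
of $\Gamma$ and $d_j$ their degrees. Let $\alpha_0,\dots,\alpha_r$ be the
corresponding roots, with $-\alpha_0$ the highest root, and put
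$$\ell_j(y)=\la\alpha_j,y\ra+2\pi\delta_{j0},\qquad\text{so that}\quad
\sum_j d_j\ell_j=2\pi .$$
For a conjugacy class $\gamma$, let $c_\gamma$ be the order of its centralizer and
$e^{\pm2\pi\ii f_\gamma}$, $0\le f_\gamma\le\frac12$, its eigenvalues on $\C^2$.
The potentials $F_g$ of $\X$ depend on $Q=e^{-t}$ and on one variable
$\tau_\gamma$ for each $\gamma\ne1$. They are defined in section \ref{Aside}, and
the correlators $\omega_{g,n}$ of \eqref{toda} in section \ref{rec}.

\begin{thm}\label{main}
There is a point $u^*\in\C^r$ with the following properties for all small $Q>0$.
Near $u^*$ a branch of $y$ is single-valued on $|\lambda|=1$, and its period
$\Pi=\frac1{2\pi\ii}\oint y\,d\lambda/\lambda\in\fh$ is a local coordinate.
Define $\tau$ by
\begin{equation}\label{mirrormap}
\ell_j(\Pi)=\frac{2\pi d_j}{|\Gamma|}
+\sum_{\gamma\neq1}\frac{2\sin(\pi f_\gamma)\,\varrho_j(\gamma)}{c_\gamma}\,\tau_\gamma .
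\end{equation}
Then the following are identities of Taylor series in $\tau$, whose coefficients
are convergent series in $Q$:
\begin{align}
F_g&=\frac1{2-2g}\sum_a\Res_a\Big(\int_a y\,dx\Big)\,\omega_{g,1},\qquad g\ge2,\label{Fg}\\
\partial F_1&=\sum_a\Res_a\Big(\int_a \partial y\,dx\Big)\,\omega_{1,1},\label{F1}\\
\partial\partial'\partial''F_0&=-\sum_a\Res_a
\frac{\partial y\,\partial'y\,\partial''y\,(dx)^2}{dy}.\label{F0}
\end{align}
Here $a$ runs over the $2r+2$ branch points, and $\partial,\partial',\partial''$
are any of $\partial_t,\partial_{\tau_\gamma}$, taken at fixed $x$. Moreover, every
stable $\omega_{g,n}$ is the generating function \eqref{doss} of the ancestor
invariants of $\X$.
\end{thm}

The right side of \eqref{F0} is the usual residue formula for the Seiberg-Witten
prepotential of the Toda curves. The change of variables \eqref{mirrormap} is the
one familiar from the crepant resolution conjecture for $[\C^2/\Gamma]$ \cite{BG}.

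The proof takes its key idea from \cite[\S3.1]{BGST}. There, a multi-cut problem
that cannot be solved in general is restricted to a symmetric slice of its
parameters. On the slice a symmetrized exponential of the resolvent has no cuts,
so it is a polynomial, and this gives the curve; the device goes back to
\cite{HY}. In \cite{BGST} the slice serves to tell two families of curves apart.
We use it to show that two theories coincide. Our slice is $\tau=0$, and the
symmetrized exponentials are the characters $\chi_k$, as in the work of Nekrasov
and Pestun on quiver gauge theories \cite{NP}. One slice is enough because we
determine the whole $R$-matrix on it, and the $R$-matrix at one point determines
it at all others. Comparing $R$-matrices is the method of \cite{FLZ}, and
\cite{FLM} also takes its boundary data from the orbifold locus, at $Q=0$.

In section \ref{Aside} we compute the $R$-matrix of $\X$ at $\tau=0$. In section
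\ref{Bside} we find the symmetric Toda curve, study its deformations and prove
Theorem \ref{main}. Two integrals are evaluated in the appendix.

Two neighbouring questions are not settled here. We treat the orbifold and not its
crepant resolution, which should be reached by continuing the same functions to
large imaginary $\Pi$. Also, we interpret the $\omega_{g,n}$ as ancestor
invariants, and do not define the open invariants of $\X$ that they are expected
to count.

\section{The $A$-model side: Gromov-Witten theory of $\X$}\label{Aside}

\subsection{The cohomological field theory}
Let $\C^*$ act on $\X$ with two fixed points $p_\pm\cong B\Gamma$, with weight
$\mp1$ along $\PP^1$ and weights $\pm\frac12,\pm\frac12$ along the fibre. Let $H$
be the hyperplane class, lifted so that $H|_{p_\pm}=\mp\frac12$. For
$\gamma\neq1$ let $\h_\gamma$ be the unit of the twisted sector $\gamma$, which has
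age one. Put $\h_1=-H$, $\tau_1=t$ and $\partial_\gamma=\partial/\partial\tau_\gamma$.
The notation $\tau=0$ refers to the twisted variables only.

The potential $F_g$ is the generating function of genus $g$ equivariant invariants
with insertions $\sum_\gamma\tau_\gamma\h_\gamma$. In positive degree the moduli
spaces are compact, and the invariants do not depend on the torus. Let
$\Omega_{g,n}$ be the Gromov-Witten cohomological field theory at the point
$\sum_\gamma\tau_\gamma\h_\gamma$. Its coefficients lie in $\C[[Q,\tau]]$, and
\begin{equation}\label{FOmega}
\partial_{\gamma_1}\cdots\partial_{\gamma_n}F_g
=\int_{\overline{\mathcal M}_{g,n}}\Omega_{g,n}(\h_{\gamma_1},\dots,\h_{\gamma_n}),
\qquad 2g-2+n>0 .
\end{equation}

At $Q=\tau=0$ the Frobenius algebra is the sum of two copies of the centre of
$\C\Gamma$, one for each fixed point \cite{JK}. The restrictions of
$\pm2\h_\gamma$ to $p_\pm$ multiply as class sums, and $\h_\gamma|_{p_\pm}$ pairs
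with $\h_{\gamma^{-1}}|_{p_\pm}$ to $\mp1/c_\gamma$. The theory is therefore
semisimple. It has an orthonormal frame $e_a$ of multiples of idempotents, indexed
by $a=(j,\pm)$, in which
\begin{equation}\label{frame}
\h_\gamma\big|_{Q=\tau=0}=\sum_{j,\pm}\epsilon_\pm\frac{\varrho_j(\gamma)}{c_\gamma}\,e_{j\pm},
\qquad \epsilon_+=\ii,\quad\epsilon_-=1 .
\end{equation}
We identify a constant class $v$ with the column of its components $v^a$ in this
moving frame. The unit is $\one$, and $X=\diag(x_a)$ is the matrix of canonical
coordinates. We use the conventions of \cite{PPZ} for the action of $R$-matrices.

\begin{prop}[Givental \cite{Gi}, Teleman \cite{Te}]\label{GT}
There is a unique symplectic series $N(z)=1+N_1z+\cdots$ such that $\Omega$ is
obtained from its degree zero part by the unit-preserving action of $R=N^{-1}$.
For $\partial=\partial_\gamma$ and $v$ constant,
\begin{equation}\label{flat}
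\begin{gathered}
\partial_\gamma X=\diag(\h_\gamma^a/\one^a),\qquad
\partial v=[\partial X,N_1]\,v,\\
\partial N=z^{-1}[\partial X,N]-N\,[\partial X,N_1].
\end{gathered}
\end{equation}
\end{prop}

For equivariant orbifold theories see also \cite[\S6]{BCR}. The equations
\eqref{flat} express the fact that $e^{-X/z}N$ inverts a fundamental solution of
the quantum differential equation:
\begin{equation}\label{qde}
-z\,\partial\big(e^{-X/z}Nv\big)=e^{-X/z}N\,(\partial X)\,v .
\end{equation}

\begin{lem}\label{rigid}
Let $N$, $\one$ and the $\h_\gamma$ be power series in $\tau$ which solve
\eqref{flat}, with all $\one^a$ invertible. Each of their Taylor coefficients is a
universal polynomial in their values at $\tau=0$ and in the $1/\one^a|_{\tau=0}$.
\end{lem}
\begin{proof}
The last equation gives $\partial N_m$ in terms of $\partial X$, $N_1$, $N_m$ and
$N_{m+1}$. So every first derivative of an unknown is a polynomial in finitely many
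unknowns and the $1/\one^a$. Differentiate repeatedly.
\end{proof}

\subsection{The $R$-matrix on the symmetric slice}
For $f=f_\gamma$ put $P_\gamma(Q)={}_2F_1(f,1-f;1;Q)$, so that $P_1=1$. In terms of
Bernoulli polynomials and numbers, define
\begin{align*}
\mathcal S_f(s)&=\exp\sum_{m\ \mathrm{odd}}
\frac{2B_{m+1}(f)-2^{-m}B_{m+1}}{m(m+1)}\,s^{-m},\\
K_\gamma(s)&=\mathcal S_f(s)\,\frac{{}_2F_1(s+f,s+1-f;2s+1;Q)}{P_\gamma(Q)} .
\end{align*}
We regard $K_\gamma$ as a series in $Q$ whose coefficients are Laurent series in
$1/s$.

\begin{prop}\label{Aslice}
At $\tau=0$, normalize the canonical coordinates by
$\delta_{j\pm}:=x_{j\pm}\mp t/2\in Q\,\C[[Q]]$. Then
\begin{equation}\label{Aformula}
(N\h_\gamma)^{j\pm}=\epsilon_\pm\frac{\varrho_j(\gamma)}{c_\gamma}\,
e^{\delta_{j\pm}/z}\,K_\gamma\Big(\!\pm\frac1{2z}\Big).
\end{equation}
\end{prop}
\begin{proof}
Let $\phi_m,\phi^m$ be dual bases of the Chen-Ruan cohomology, and set
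$$L(z)v=v+\sum_m\sum_{d>0}Q^d
\Big\la v,\frac{\phi_m}{-z-\psi}\Big\ra_{0,2,d}\,\phi^m .$$
Consider a two-pointed genus zero stable map with monodromy $\gamma$ at the first
marking. Its $\Gamma$-cover is induced from the cyclic group $C$ generated by a
representative of $\gamma$. The moduli space for $C$ is thus an \'etale cover of
degree $c_\gamma/|C|$ of the one for $\Gamma$, with the same obstruction theory.
The Poincar\'e pairings differ by the same factor. Hence $L$ preserves the sector
$\gamma$, and acts on it as it does for the toric orbifold
$[\mathcal O(-1)^{\oplus2}/C]$.

Apply the mirror theorem \cite{CCIT} to that orbifold, extended by the box element
$\gamma\ne1$. The term of the $I$-function which is linear in the extra variable is
$e^{-tH/z}I_\gamma\h_\gamma$, where
$$I_\gamma(z)=\sum_{d\ge0}Q^d\,
\frac{\prod_{m=0}^{d-1}\big(H+(m+f)z\big)\big(H+(m+1-f)z\big)}
{\prod_{m=1}^d\big((H+mz)^2-\frac14\big)} .$$
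Since $I_\gamma=P_\gamma+O(1/z)$, the mirror map multiplies the extra variable by
$P_\gamma$ to first order. Therefore $L(-z)\h_\gamma=I_\gamma(z)\h_\gamma/P_\gamma$.
The same formula holds for $\gamma=1$, $f=0$, by differentiating in $t$ the
$I$-function of the conifold, whose mirror map is trivial. Restricting to the fixed
points gives
\begin{equation}\label{Lformula}
L(z)\h_\gamma\big|_{p_\pm}=\frac{{}_2F_1(s+f,s+1-f;2s+1;Q)}{P_\gamma(Q)}\,
\h_\gamma\big|_{p_\pm},\qquad s=\pm\frac1{2z}.
\end{equation}

At $Q=0$ the theory consists of Hurwitz-Hodge classes at $p_\pm$. By Tseng's
Riemann-Roch formula \cite{Ts}, $N$ then acts on a sector with weights $w_i$ and
ages $f_i$ as the scalar
$$\exp\sum_{i=1}^3\sum_{m\ge1}\frac{(-1)^{m+1}B_{m+1}(f_i)}{m(m+1)}
\Big(\frac z{w_i}\Big)^m .$$
For the sector $\gamma$ at $p_\pm$ this equals $\mathcal S_f(\pm1/2z)$.

Finally, $e^{-X/z}N$ and $N|_{Q=0}\,e^{tH/z}L$ both satisfy \eqref{qde} for
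$\partial=\partial_t$, and they agree to leading order in $Q$. Their ratio is
independent of $t$, and has the form $e^{tH/z}(1+\sum_{d>0}M_dQ^d)e^{-tH/z}$. This
forces $(dz-\mathrm{ad}H)M_d=0$, so $M_d=0$ over $\C((z))$. The two solutions are
equal, and \eqref{frame} and \eqref{Lformula} give \eqref{Aformula}.
\end{proof}

\section{The $B$-model side: Toda curves and topological recursion}\label{Bside}

\subsection{The symmetric curve}
Let $A$ be the adjacency matrix of the McKay graph. Then
$\la\alpha_j,\alpha_l\ra=2\delta_{jl}-A_{jl}$, the only linear relation among the
$\alpha_j$ is $\sum d_j\alpha_j=0$, and
\begin{equation}\label{mckay}
\sum_lA_{jl}\,\varrho_l(\gamma)=2\cos(2\pi f_\gamma)\,\varrho_j(\gamma).
\end{equation}
Call $j$ \emph{even} or \emph{odd} according as $\varrho_j(-1)=d_j$ or $-d_j$.
Roots of the same parity are orthogonal, and
\begin{equation}\label{parity}
\sum_{j\ \mathrm{even}}d_j\varrho_j(\gamma)=\tfrac12|\Gamma|(\delta_{\gamma,1}+\delta_{\gamma,-1}),
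\qquad
\sum_{j\ \mathrm{odd}}d_j\varrho_j(\gamma)=\tfrac12|\Gamma|(\delta_{\gamma,1}-\delta_{\gamma,-1}).
\end{equation}
The curve \eqref{toda} depends on $x$ only through $\xi=\sqrt Q\cosh x$. We write
$\xi=\cos\vartheta$, with principal branch $0<\mathrm{Re}\,\vartheta<\pi$. This
relation is a form of the mirror curve of the resolved conifold, and $\vartheta$
plays the part of the resolvent. Put $\vartheta_j=\vartheta$ for $j$ even and
$\vartheta_j=\pi-\vartheta$ for $j$ odd. By \eqref{parity} there is a unique
$y^*(\vartheta)\in\fh$ with
$$\ell_j(y^*)=\frac{4d_j}{|\Gamma|}\,\vartheta_j,\qquad j=0,\dots,r .$$

\begin{lem}\label{poly}
There is a point $u^*\in\C^r$ such that
$\chi_k(e^{\ii y^*})=u_k^*-2\delta_{k\star}\cos\vartheta$ for all $k$.
\end{lem}
\begin{proof}
Let $\nu=\frac12\sum_{j\ \mathrm{even}}d_j\alpha_j=-\frac12\sum_{j\ \mathrm{odd}}d_j\alpha_j$.
Then $\la\alpha_j,\nu\ra=\pm d_j$ according to parity. So $\nu$ is an integral
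weight, $|\nu|^2=|\Gamma|/4$, and $dy^*/d\vartheta=4\nu/|\Gamma|$.

The affine reflections $y\mapsto y-\ell_j(y)\alpha_j$ act on $e^{\ii y}$ through
$W$. The product of the even ones sends $y^*(\vartheta)$ to $y^*(-\vartheta)$, and
the product of the odd ones sends it to $y^*(2\pi-\vartheta)$. Hence the
exponential sum $\chi_k(e^{\ii y^*})$ is even and $2\pi$-periodic in $\vartheta$.
It is a polynomial in $\cos\vartheta$.

To find its degree, let $\nu^+=\sum n_k\varpi_k$ be the dominant conjugate of $\nu$,
where the $\varpi_k$ are the fundamental weights. The frequencies in
$\chi_k(e^{\ii y^*})$ are at most
$$m_k=4\la\varpi_k,\nu^+\ra/|\Gamma|>0 .$$
If $n_k>0$, exactly one weight attains this bound, so $m_k$ is the degree and is an
integer. But $\sum n_km_k=4|\nu|^2/|\Gamma|=1$. Therefore $\nu^+$ is a fundamental
weight of square length $|\Gamma|/4$. The diagonal entries $|\varpi_k|^2$ of the
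inverse Cartan matrix have a strict maximum at $k=\star$, equal to $r-2$, $6$, $12$,
$30$ in types $D_r$, $E_6$, $E_7$, $E_8$. In each case this is $|\Gamma|/4$, so
$\nu^+=\varpi_\star$ (compare \cite{St2}).

By the Cauchy-Schwarz inequality $m_k<1$ for $k\neq\star$, and those characters are
constant. The character $\chi_\star$ has degree one, with leading term
$e^{\ii\la\nu,y^*\ra}=e^{\ii(\vartheta-\pi)}$.
\end{proof}

So $y^*$ solves \eqref{toda} at $u=u^*$, for every $Q$. We next deform it.

\begin{lem}\label{deform}
For $u$ near $u^*$, $y^*$ deforms holomorphically to a multivalued solution
$y(\xi;u)$ of \eqref{toda} with the following properties.
\begin{enumerate}
\item It is locally holomorphic in $\xi$ outside small discs around $\xi=\pm1$.
\item In the disc around $1$, for each even $j$, $\ell_j(y)^2$ is holomorphic with a
single simple zero $\xi_j(u)$. The component of $y$ orthogonal to the even roots is
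holomorphic there. The same holds at $-1$ for the odd roots.
\item Near $\xi=\infty$, $y-y^*$ is a holomorphic function of $u$ and of
$\varepsilon=e^{-\ii\vartheta/|\Gamma|}$ which vanishes at $\varepsilon=0$.
\end{enumerate}
\end{lem}
\begin{proof}
The $\chi_k$ identify $T/W$ with $\C^r$, and their Jacobian is the Weyl denominator
\cite{St1}. If $0<\mathrm{Re}\,\vartheta<\pi$, then $\mathrm{Re}\,y^*$ lies in the
open alcove $\{\ell_j>0\}$, so $e^{\ii y^*}$ is regular. If
$\mathrm{Re}\,\vartheta=0$, the only walls through $\mathrm{Re}\,y^*$ are $\ell_j=0$
with $j$ even, and $\ell_j(y^*)\neq0$ unless $\vartheta=0$. The case
$\mathrm{Re}\,\vartheta=\pi$ is the same. The implicit function theorem gives (1) on
compact sets.

At $\vartheta=0$ the stabilizer of $e^{\ii y^*}$ is generated by the commuting even
reflections. The $\ell_j^2$ with $j$ even, together with the orthogonal component,
are thus local coordinates on $T/W$. Each $\ell_j(y^*)^2$ has a simple zero at
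$\xi=1$, and a simple zero persists under deformation. This proves (2).

For (3), write $y=y^*+\eta$ and
$E_k(\eta,\varepsilon)=e^{-\ii m_k\vartheta}\chi_k(e^{\ii y})$, which is a polynomial
in $\varepsilon$. The equations become
$$E_k(\eta,\varepsilon)-E_k(0,\varepsilon)=(u_k-u_k^*)\,\varepsilon^{|\Gamma|m_k},$$
where $|\Gamma|m_k$ is a positive integer. The Jacobian of $E$ at $\eta=0$ is a
constant times
$e^{-\ii\vartheta\sum m_k}\prod_{\alpha>0}\sin\frac12\la\alpha,y^*\ra$. The
prefactor exactly cancels the growth of the factors with $\la\alpha,\nu\ra\neq0$. The
other factors are constant, and they are nonzero by regularity. So the implicit
function theorem applies at $\varepsilon=0$.
\end{proof}

\subsection{Differentials and the mirror map}
Fix $0<Q<1$ and take $u$ near $u^*$. The unit circle $|\lambda|=1$ maps to the
segment $[-\sqrt Q,\sqrt Q]$, on which we use the branch of $y$ deforming the
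principal one. Each $\xi_j$ has two preimages $x_{j\pm}$. At $u^*$ they are
$\pm\bar x$ for $j$ even and $\pm\bar x+\pi\ii$ for $j$ odd, where
$$\bar x=t/2+\log\big(1+\sqrt{1-Q}\,\big).$$
At $a=(j,\pm)$ define a local coordinate by $x=x_a+\zeta_a^2/2$.

Let $\mathbb L$ be the local system with fibre $\fh$ given by the linear part of the
monodromy of $y$. The derivatives of $y$ are sections of $\mathbb L$. For a section
or an $\mathbb L$-valued form $\eta$, continued radially from the unit circle to a
neighbourhood of $a$, put
$$\eta_a=\tfrac12\la\alpha_j,\eta\ra,\qquad\text{and likewise}\quad y_a=\tfrac12\ell_j(y).$$
These are odd under $\zeta_a\mapsto-\zeta_a$. Let $\V$ be the vector bundle on $\PP^1$
whose sections are the locally square integrable holomorphic $\mathbb L$-valued
$1$-forms. Near each of the four clusters of branch points it has a frame made of the
forms $\alpha_j\,d\zeta_{j\pm}$ and of constant vectors orthogonal to these roots,
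times $dx$. So $\V$ varies holomorphically with $u$, also at $u^*$ where the points of
a cluster coincide. At $\lambda=0,\infty$ square integrability means that $\eta/dx$
decays exponentially in $x$. The \emph{period} of $\eta$ is
$\frac1{2\pi\ii}\oint_{|\lambda|=1}\eta\in\fh$.

\begin{lem}\label{forms}
For $u$ near $u^*$ the following hold.
\begin{enumerate}
\item $H^1(\V)=0$, and the period is an isomorphism $H^0(\V)\to\fh$.
\item $\Pi$ is a local coordinate, and $u=u^*$ corresponds to $\tau=0$ under
\eqref{mirrormap}. There, for every $\gamma$ including $\gamma=1$,
\begin{equation}\label{dy}
\partial_\gamma y_{j\pm}=\frac{\varrho_j(\gamma)}{c_\gamma P_\gamma(Q)}\,
\frac{\cos\kappa\vartheta_j}{\sin\vartheta_j},\qquad\kappa=1-2f_\gamma .
\end{equation}
\item There is a unique symmetric meromorphic section $B$ of $\V\boxtimes\V$ with zero
period in each variable, whose only pole is $\mathrm{Id}\;dx\,dx'/(x-x')^2$ along the
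diagonal. It depends holomorphically on $u$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By Serre duality, $H^1(\V)$ is dual to the space of bounded holomorphic sections
of $\mathbb L$. The square norm of such a section is bounded and subharmonic, so the
section is constant. It is then fixed by $W$, and vanishes.

The monodromy at $0$ or $\infty$ is $(s_es_o)^{\pm1}$, where $s_e$ and $s_o$ are the
products of the even and of the odd linear reflections. If it fixes $v$, then
$v-s_ev=v-s_ov$ lies in the span of the even roots and in that of the odd roots, hence
in $\C\nu$. This vector determines $v$, so the fixed space is $\C\nu$. The other $r-1$
eigenvalues are stable under conjugation, and contribute $(r-1)/2$ to the degree of
$\V$. Each branch point contributes $1/2$. Thus
$\deg\V=-2r+(r+1)+(r-1)=0$ and $h^0(\V)=r$.

At $u^*$, define $\Phi_\gamma(\vartheta)\in\fh$ by
$$\la\alpha_j,\Phi_\gamma\ra=\varrho_j(\gamma)\,\frac{\cos\kappa\vartheta_j}{\sin\vartheta_j}.$$
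By \eqref{parity} this is compatible with $\sum d_j\alpha_j=0$. Since
$\cos\kappa\pi=-\cos2\pi f_\gamma$, we have
$$\frac{\cos\kappa(\pi+\vartheta)}{\sin(\pi+\vartheta)}
-\frac{\cos\kappa(\pi-\vartheta)}{\sin(\pi-\vartheta)}
=2\cos(2\pi f_\gamma)\,\frac{\cos\kappa\vartheta}{\sin\vartheta}.$$
Together with \eqref{mckay}, this gives $\Phi_\gamma(-\vartheta)=s_e\Phi_\gamma(\vartheta)$.
Exchanging the parities gives $\Phi_\gamma(2\pi-\vartheta)=s_o\Phi_\gamma(\vartheta)$. So
$\Phi_\gamma$ is a section of $\mathbb L$. For $\gamma\ne1$ we have $\kappa<1$, it decays
at infinity, and $\Phi_\gamma dx\in H^0(\V)$. By \eqref{int1} the period of this form
pairs with $\alpha_j$ to $\varrho_j(\gamma)\sin(\pi f_\gamma)P_\gamma(Q)$. These $r$
vectors are independent, because the character table is invertible. This proves (1) at
$u^*$, hence nearby.

(2) By Lemma \ref{deform} the forms $(\partial y/\partial u_k)\,dx$ lie in $H^0(\V)$.
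Differentiating \eqref{toda} shows that they are independent. By (1), $u\mapsto\Pi$ is a
local isomorphism. The average of $\vartheta_j$ over the unit circle is $\pi/2$, so $u^*$
has $\tau=0$ for every $t$. For $\gamma\ne1$, comparing periods with \eqref{mirrormap}
gives $\partial_\gamma y=2\Phi_\gamma/(c_\gamma P_\gamma)$, which is \eqref{dy}. For
$\gamma=1$, \eqref{dy} follows from $\partial_t\vartheta_j=\frac12\cot\vartheta_j$.

(3) Averaging $d\zeta\,d\zeta'/(\zeta-\zeta')^2$ over the local monodromy gives a section
with the required pole near each point of the diagonal. Two such sections differ by a
holomorphic one. As $H^1(\V\boxtimes\V)=0$ by the K\"unneth formula, they are the polar
parts of a global section, which we symmetrize. The pole has no residue. Hence the period
in one variable is holomorphic in the other, and the double period is symmetric.
Subtracting the element of $H^0(\V)^{\otimes2}$ with the same double period gives $B$.
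Uniqueness follows from (1), and holomorphic dependence from the constancy of the
cohomology.
\end{proof}

\subsection{The recursion and its $R$-matrix}\label{rec}
On a Weyl cover the recursion is run with the kernel projected to the reflection
representation, as in \cite{Br, FLM}. We count each $W$-orbit of ramification points once.

\begin{defn}
On the disjoint union of the $2r+2$ discs with coordinates $\zeta_a$, let $y=y_a$, and for
$a=(j,\pm)$, $b=(l,\pm)$ let
$$\omega_{0,2}\big|_{a,b}=\tfrac14\la\alpha_j\otimes\alpha_l,B\ra
+\frac{\delta_{ab}}2\,\frac{dx\,dx'}{(x-x')^2}
=\delta_{ab}\frac{d\zeta\,d\zeta'}{(\zeta-\zeta')^2}+\text{holomorphic}.$$
The other correlators are defined by the recursion of \cite{EO1},
\begin{multline*}
\omega_{g,n+1}(p,J)=\sum_a\Res_{\zeta_a=0}
\frac{\int_{-\zeta_a}^{\zeta_a}\omega_{0,2}(\cdot,p)}{4\,y_a\,dx}
\Big(\omega_{g-1,n+2}(\zeta_a,-\zeta_a,J)\\
+\sum{}'\,\omega_{g_1,|I|+1}(\zeta_a,I)\,\omega_{g-g_1,n-|I|+1}(-\zeta_a,J\setminus I)\Big),
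\end{multline*}
where the primed sum over $g_1$ and $I\subset J$ omits the terms containing $\omega_{0,1}$.
\end{defn}

Call a meromorphic section of $\V$ \emph{normalized} if its period vanishes. By Lemma
\ref{forms}(1), there is exactly one normalized section with given principal parts. Let
$\theta_a$ be the one whose only pole is $(\theta_a)_a=d\zeta_a/\zeta_a^2+\cdots$. It is
also the value of $B_a/d\zeta_a$ at $\zeta_a=0$. Put $\D\eta=d(\eta/dx)$ and
$$\check N^b_a(z)=-\sqrt{\frac z{2\pi}}\int(\theta_a)_b\,e^{-\zeta_b^2/2z}=\delta_{ab}+O(z).$$
Such Gaussian integrals are taken term by term, with the rule that exact forms integrate
to zero.

Let $h$ be $dy/dx$ or $-\partial_\gamma y$. By Lemma \ref{deform}, $h$ tends exponentially
fast, at $\lambda=0,\infty$, to limits which do not depend on $(t,\tau)$. The period of
$h\,dx$ does not depend on $(t,\tau)$ either. Define a column $v$ by
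$h_a=-v^a/\zeta_a+O(\zeta_a)$, and call it $\check\one$ or $\check\h_\gamma$ respectively.
The form $dh$ is normalized, so
\begin{equation}\label{dh}
dh=\sum_av^a\theta_a,\qquad
(\check Nv)^b=-\frac1{\sqrt{2\pi z}}\int h_b\,e^{-\zeta_b^2/2z}\,dx .
\end{equation}
In the same way,
\begin{equation}\label{DB}
(\D\otimes1+1\otimes\D)B=-\sum_a\theta_a\otimes\theta_a .
\end{equation}
Indeed the left side is regular on the diagonal and normalized in the first variable, and
it has the same principal parts as the right side. The second term of $\omega_{0,2}$ is
killed by $\D\otimes1+1\otimes\D$. Equation \eqref{DB}, and \eqref{dh} for $h=dy/dx$, are
the hypotheses of the next result.

\begin{prop}[Eynard \cite{Ey}, Dunin-Barkowski-Orantin-Shadrin-Spitz \cite{DOSS}]\label{EDOSS}
The series $\check N$ is symplectic. Let $\check\Omega$ be obtained, by the
unit-preserving action of $\check N^{-1}$, from the semisimple topological field theory
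with orthonormal frame $e_a$ and unit $\sum\check\one^ae_a$. Then, for $n\geq1$ and
$2g-2+n>0$,
\begin{equation}\label{doss}
\omega_{g,n}=\sum_{a_i,k_i}\int_{\overline{\mathcal M}_{g,n}}
\check\Omega_{g,n}(e_{a_1},\dots,e_{a_n})\prod_{i=1}^n\psi_i^{k_i}\;
\bigotimes_{i=1}^n(-\D)^{k_i}\theta_{a_i}.
\end{equation}
\end{prop}

\begin{lem}\label{Bflat}
The data $\check X=\diag(x_a)$, $\check N$, $\check\one$, $\check\h_\gamma$ satisfy
\eqref{flat} and \eqref{qde}.
\end{lem}
\begin{proof}
At fixed $x$ we have $\partial\zeta_b=-\partial x_b/\zeta_b$. Applied to $y_b$, this gives
$\check\h_\gamma^b=\check\one^b\,\partial_\gamma x_b$, the first equation. It also shows
that, near $b$, the derivative of a form $\eta$ at fixed $x$ is $-\partial x_b\,\D\eta$ plus
its derivative at fixed $\zeta_b$. The latter is holomorphic when $\eta=\theta_a$ or
$\eta=h\,dx$.

The forms $\partial\theta_a$, $\D\theta_a$ and $\partial h\,dx$ are normalized, and they
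decay at $0$ and $\infty$. For $b\neq a$ the constant term of $(\theta_a)_b/d\zeta_b$ is
$-(\check N_1)^b_a$. Comparing principal parts therefore gives
$$\partial\theta_a=-\partial x_a\,\D\theta_a-\sum_b[\partial\check X,\check N_1]^b_a\,\theta_b,
\qquad
\partial h\,dx=-\sum_a\partial x_a\,v^a\,\theta_a .$$
Now integrate against $e^{-x/z}$ near each branch point. This operation commutes with
$\partial$ and turns $\D$ into multiplication by $1/z$. The first identity becomes the
equation for $\partial\check N$, and the second becomes \eqref{qde}. Together they give the
equation for $\partial v$.
\end{proof}

\subsection{Comparison of the two sides}
\begin{proof}[Proof of Theorem \ref{main}]
Lemmas \ref{poly}--\ref{forms} provide $u^*$ and the coordinates $\tau$. We first compare
the two sides at $\tau=0$.

Let $a=(j,+)$, subtract $\pi\ii$ from $x$ if $j$ is odd, and put $w=\ii\vartheta_j$. Then
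$\cosh w=\sqrt Q\cosh x$. Fix the sign of $\zeta_a$ by $w/\zeta_a>0$, and let $s=1/2z$. By
\eqref{dy} and \eqref{dh}, $(\check N\check\h_\gamma)^{j+}$ is the asymptotic series, as
$s\to+\infty$, of
$$\frac{\ii\,\varrho_j(\gamma)}{c_\gamma P_\gamma}\sqrt{\frac s\pi}
\int_{w\in\mathbb R}e^{-2s(x-\bar x)}\,\frac{\cosh\kappa w}{\sinh w}\,dx .$$
The integral is evaluated in the appendix. By \eqref{int2} and \eqref{stirling},
$$(\check N\check\h_\gamma)^{j+}=\ii\,\frac{\varrho_j(\gamma)}{c_\gamma}\,
e^{\check\delta/z}K_\gamma\Big(\frac1{2z}\Big),\qquad
\check\delta=\log\frac{1+\sqrt{1-Q}}2=\bar x-\frac t2-\log 2 .$$
The symmetry $x\mapsto-x$ exchanges $(j,+)$ and $(j,-)$. With the choice
$\zeta_{j-}=-\ii\zeta_{j+}$, it replaces $z$ by $-z$ and the prefactor $\ii$ by $1$. We thus
obtain \eqref{Aformula} for $\check N\check\h_\gamma$, with $\pm\check\delta$ in place of
$\delta_{j\pm}$.

For $\gamma=1$, the components of $N\h_\gamma$ and of $\check N\check\h_\gamma$ are
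invertible elements of $\C[[z,Q]]$. Their ratio $e^{(\delta_{j\pm}\mp\check\delta)/z}$ can
lie in this ring only if $\delta_{j\pm}=\pm\check\delta$. Hence $X-\check X$ is constant, and
$N\h_\gamma=\check N\check\h_\gamma$ for all $\gamma$. Setting $z=0$ gives
$\h_\gamma=\check\h_\gamma$. The first equation of \eqref{flat}, with $\gamma=1$, then gives
$\one=\check\one$.

These identities hold for all $t$, so we may differentiate them using \eqref{qde}. It follows
that $N-\check N$ annihilates both $\h_\gamma$ and $(\partial_tX)\h_\gamma$. Now $\partial_tX$
acts as $\pm1/(2\sqrt{1-Q})$ on the components $(j,\pm)$. Therefore $N-\check N$ annihilates
the $+$ and $-$ parts of each $\h_\gamma$ separately. Each part is a nonzero multiple of the
column $(\varrho_j(\gamma))_j$ of the character table, so these vectors form a basis. Thus
$N=\check N$ at $\tau=0$. All the quantities just computed are holomorphic in one fixed disc
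around $Q=0$.

By Proposition \ref{GT} and Lemma \ref{Bflat}, both sides solve \eqref{flat}. By Lemma
\ref{rigid} they agree to all orders in $\tau$. Hence $\Omega=\check\Omega$, and \eqref{doss}
expresses $\omega_{g,n}$ through the ancestor invariants of $\X$.

It remains to extract the potentials. For $h=dy/dx$ or $-\partial_\gamma y$ and $k\geq0$, the
pairing $\la h,\D^k\theta_a\ra$ is a meromorphic form on $\PP^1$ which is regular at $0$ and
$\infty$. The residue theorem gives $\sum_b\Res_b\,h_b\,(\D^k\theta_a)_b=0$. Integrating by
parts, we find
\begin{align*}
\sum_b\Res_b\Big(\int_by\,dx\Big)(-\D)^k\theta_a&=-\delta_{k1}\,\one^a,\\
\sum_b\Res_b\Big(\int_b\partial_\gamma y\,dx\Big)(-\D)^k\theta_a&=\delta_{k0}\,\h_\gamma^a .
\end{align*}
The first formula, \eqref{doss} and the dilaton equation give \eqref{Fg}. The second formula
and \eqref{FOmega} give \eqref{F1}. Finally
$\Omega_{0,3}(v,v',v'')=\sum_av^av'^av''^a/\one^a$, and this is the right side of \eqref{F0}.
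\end{proof}

\begin{remark}
At $\tau=0$, Frobenius' character formula turns \eqref{F0} into
$$\partial_{\gamma_1}\partial_{\gamma_2}\partial_{\gamma_3}F_0
=-\frac{n(\gamma_1,\gamma_2,\gamma_3)}
{|\Gamma|\,(1-Q)\,P_{\gamma_1}(Q)P_{\gamma_2}(Q)P_{\gamma_3}(Q)},$$
where $n$ counts the triples in the three conjugacy classes whose product is $1$. For
$\gamma_1=\gamma_2=\gamma_3=1$ this is the multiple cover formula for the conifold, divided by
$|\Gamma|$.
\end{remark}

\appendix
\section{Two hypergeometric integrals}
Let $\kappa=1-2f$. On the unit circle $\cos\vartheta=\sqrt Q\cos\varphi$. The part of
$\cos\kappa\vartheta/\sin\vartheta$ which is even in $\cos\vartheta$ equals
$\sin(\pi f)\,{}_2F_1(f,1-f;\frac12;\cos^2\vartheta)$, and the average of $\cos^{2d}\varphi$ is
$(\frac12)_d/d!$. Hence
\begin{equation}\label{int1}
\frac1{2\pi}\int_0^{2\pi}\frac{\cos\kappa\vartheta}{\sin\vartheta}\,d\varphi
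=\sin(\pi f)\,{}_2F_1(f,1-f;1;Q).
\end{equation}

Next let $\cosh w=\sqrt Q\cosh x$ with $x>0$, so that $dx/\sinh w=dw/(\sqrt Q\sinh x)$. Lagrange
inversion and Euler's beta integral give
\begin{gather*}
\frac{e^{-2sx}}{\sqrt Q\sinh x}=2\sum_{d\ge0}\binom{2s+2d}{d}\frac{Q^{s+d}}{(2\cosh w)^{2s+2d+1}},\\
\int_{\mathbb R}\frac{\cosh\kappa w\,dw}{(2\cosh w)^\sigma}
=\frac{\Gamma(\frac{\sigma+\kappa}2)\,\Gamma(\frac{\sigma-\kappa}2)}{2\,\Gamma(\sigma)} .
\end{gather*}
For $s>0$ all terms are positive, and summing them yields
\begin{multline}\label{int2}
\int_{w\in\mathbb R}e^{-2sx}\,\frac{\cosh\kappa w}{\sinh w}\,dx\\
=Q^s\,\frac{\Gamma(s+f)\,\Gamma(s+1-f)}{\Gamma(2s+1)}\;{}_2F_1(s+f,s+1-f;2s+1;Q).
\end{multline}
By Stirling's series,
\begin{equation}\label{stirling}
\frac{\Gamma(s+f)\,\Gamma(s+1-f)}{\Gamma(2s+1)}\sim\sqrt{\frac\pi s}\;4^{-s}\,\mathcal S_f(s),
\qquad s\to+\infty .
\end{equation}

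In the proof of Theorem \ref{main} the expansions in $1/s$ and in $Q$ were interchanged. To
justify this, note that
$$e^{x-\bar x}=\frac{\cosh w+\sqrt{\cosh^2w-Q}}{1+\sqrt{1-Q}},\qquad
\sqrt Q\sinh x=\sqrt{\cosh^2w-Q}$$
are holomorphic in $Q$ near $0$. For small complex $Q$ and real $w$ we have
$\mathrm{Re}(x-\bar x)\ge c\min(w^2,|w|)$ with $c>0$. So Laplace's expansion of
$e^{2s\bar x}$ times \eqref{int2} is uniform in a disc around $Q=0$, and Taylor coefficients in
$Q$ may be taken term by term.

\end{document}
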